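\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Thm}[subsection]{Theorem}
\newtheorem{Cor}[subsection]{Corollary}
\newtheorem{Lem}[subsection]{Lemma}
\newtheorem{Prop}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[subsection]{Definition}
\numberwithin{equation}{section}

\newcommand\CC{\mathbb{C}}
\newcommand\calD{\mathcal{D}}
\newcommand\calO{\mathcal{O}}
\newcommand\calR{\mathcal{R}}
\newcommand\grp{\mathfrak{p}}
\newcommand\grq{\mathfrak{q}}
\newcommand\grb{\mathfrak{b}}
\newcommand\Der{\operatorname{Der}}
\newcommand\Spec{\operatorname{Spec}}
\newcommand\Proj{\operatorname{Proj}}
\newcommand\Sym{\operatorname{Sym}}
\newcommand\gr{\operatorname{gr}}

\begin{document}

\title[Nakai's conjecture for cones]{Differential operators on singular
varieties and Nakai's conjecture for cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

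\begin{abstract}
Nakai's conjecture predicts that a complex variety is smooth if its
differential operators are generated by functions and vector fields. We prove
it for the affine cone over an arbitrary reduced projective scheme, with no
restriction on the dimension or on the singularities.

We also show that a normal surface satisfies Nakai's hypothesis exactly when
its tangent sheaf is locally free. Thus in dimension two the conjectures of
Nakai and of Zariski--Lipman are equivalent.

Both results follow from a bound on the boundary of the cotangent bundle,
obtained by reduction modulo $p$. The same bound shows that the symbols of
differential operators on the cone over a projective manifold can form a
finitely generated algebra only if the manifold has big tangent bundle.
\end{abstract}

\maketitle

%------------------------------------------------------------------
\section{Introduction}

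\subsection{}
Let $R$ be a reduced finitely generated algebra over $\CC$, and let $D(R)$ be
Grothendieck's algebra of differential operators on $R$, filtered by order.
Write $\Delta(R)\subset D(R)$ for the subalgebra generated by $R$ and the
module of derivations $\Der(R)$. When $\Spec R$ is smooth, three things are
true:

a) $D(R)$ is noetherian;

b) $\gr D(R)$ is finitely generated;

c) $D(R)=\Delta(R)$.

Bernstein, Gelfand and Gelfand \cite{BGG} found that all three fail on the cone
over a smooth plane cubic. Bezrukavnikov, Braverman and Positselskii
\cite{BBP} showed that a) nevertheless survives on the affine closure of the
basic affine space $G/U$. Their proof depends on the Fourier transforms of
functions, which are operators of negative degree and, in general, of high
order.

One wants to know which of these properties can survive on a singular variety,
and which operators are needed for this. For c) the expected answer is
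\emph{Nakai's conjecture} (see \cite{MV}): if $D(R)=\Delta(R)$, then $\Spec R$
is smooth. Our methods apply under a weaker hypothesis. We say that $D(R)$ is
\emph{finite over} $\Delta(R)$ if it is finitely generated as a right
$\Delta(R)$-module.

\subsection{Cones}
The main result of the paper is Nakai's conjecture for homogeneous equations.

\begin{Thm}\label{T:cone}
Let $I\subsetneq\CC[x_1,\dots,x_n]$ be a homogeneous radical ideal and let
$R=\CC[x_1,\dots,x_n]/I$. If $D(R)$ is finite over $\Delta(R)$, in particular
if $D(R)=\Delta(R)$, then $R$ is a polynomial ring.
\end{Thm}

We deduce it in Section \ref{S:cones} from a statement about more general
gradings.

\begin{Thm}\label{T:graded}
Let $R=\bigoplus_{j\ge0}R_j$ be a reduced finitely generated graded algebra
with $R\ne R_0$. Assume that $R$ has no non-zero derivation of negative degree.
Then $D(R)$ is not finite over $\Delta(R)$.
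\end{Thm}

\begin{Cor}\label{C:hyp}
Let $f\in\CC[x_1,\dots,x_n]$, $n\ge2$, have an isolated critical point at the
origin. Assume that $f$ is weighted homogeneous of degree $d$ for weights
$0<w_i\le d/2$, and let $R=\CC[x_1,\dots,x_n]/(f)$. Then $D(R)\neq\Delta(R)$.
\end{Cor}

By a theorem of Saito \cite{Sa}, every quasi-homogeneous isolated hypersurface
singularity has an equation of this kind.

\subsection{Singularities of codimension two}
The \emph{Zariski--Lipman conjecture} says that a complex variety with locally
free tangent sheaf is smooth. Becker \cite{Be} and Rego \cite{Re} observed that
it follows from Nakai's conjecture. In codimension two we prove the converse.
No grading is needed here.

\begin{Thm}\label{T:two}
Let $Y=\Spec R$ be an irreducible variety with normalization $\widetilde Y$,
and assume that $D(R)$ is finite over $\Delta(R)$. Then smooth points of
$\widetilde Y$ map to smooth points of $Y$, and the tangent sheaf of
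$\widetilde Y$ is locally free outside a closed subset of codimension at least
three.

In particular, a normal affine surface satisfies $D(R)=\Delta(R)$ if and only
if its tangent sheaf is locally free.
\end{Thm}

The Zariski--Lipman conjecture is a theorem for local complete intersections
\cite{Ka} and for log canonical varieties \cite{Dr,GK}. This gives the
following.

\begin{Cor}\label{C:lci}
Let $Y=\Spec R$ be an irreducible variety which is a local complete
intersection or has log canonical normalization. If $D(R)=\Delta(R)$, then $Y$
is smooth in codimension two. Hence Nakai's conjecture holds for all such
surfaces.
\end{Cor}

\subsection{The algebra of symbols}
Property b) can hold on a singular cone. The next theorem says that it then
forces the existence of operators of negative degree, like those used in
\cite{BBP}.

\begin{Thm}\label{T:gr}
Let $S=\bigoplus_{j\ge0}S_j$ be a normal finitely generated graded domain with
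$S\ne S_0$. If $\gr D(S)$ is finitely generated, then $D(S)$ has non-zero
elements of negative degree.

If moreover $S=\bigoplus_j H^0(X,L^j)$ for an ample line bundle $L$ on a
projective manifold $X$, then $H^0(X,\Sym^dT_X\otimes L^{-j})\neq0$ for some
$d,j>0$; that is, $T_X$ is big.
\end{Thm}

The tangent bundle is not big if $X$ is not uniruled \cite{Mi}, or if $X$ is a
hypersurface of degree at least three and dimension at least two \cite{HLS}.
So b) fails on all the corresponding cones, as it does in \cite{BGG}.

\subsection{The boundary of the cotangent bundle}
Let $Y$ be normal with smooth locus $U$. The symbols of vector fields generate
the coordinate ring of a partial compactification $Z$ of $T^*U$. In Section
\ref{S:modp} we prove that under Nakai's hypothesis $Z\setminus T^*U$ has
codimension at least two. The reason is that differential operators extend
across the singular locus of $Y$. This property is expressed by a finite
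complex of noetherian modules, so it persists modulo almost all primes. In
characteristic $p$ the operators form a coherent sheaf on $Z$, and the sections
of a non-zero torsion-free coherent sheaf cannot all extend across a divisor.

When $Y$ is a cone, the small boundary leaves room for a two-dimensional cone
in $Z$ which lies in $T^*U$ except for its vertex. The Liouville form defines a
connection on it, and this contradicts the residue theorem.

\subsection{Earlier work and limitations}
Nakai's conjecture was proved for curves by Mount and Villamayor \cite{MV}, for
monomial rings by Schreiner \cite{Sc}, and for varieties with smooth
normalization by Traves \cite{Tr}. The first assertion of Theorem \ref{T:two}
is a local form of Traves' result. Various two-dimensional cones were treated by
Vigu\'e \cite{Vi}, Ishibashi \cite{Is} and Singh \cite{Si}. To my knowledge the
closest recent work is that of Yau, Zuo and their collaborators on isolated
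homogeneous hypersurface singularities, and no novelty is claimed for that
special case. The graded case of the Zariski--Lipman conjecture is due to
Hochster \cite{Ho}. The link between operators of negative degree and bigness
of $T_X$ is due to Hsiao \cite{Hs} and Mallory \cite{Ma}.

The description of the center in characteristic $p$ is taken from \cite{BMR}.
The residue argument is a form of Atiyah's obstruction to the existence of a
connection. It also explains the absence of complete curves in twisted
cotangent bundles, cf.\ \cite{GW}.

We do not settle Nakai's conjecture in general. In particular, Theorem
\ref{T:graded} leaves out singular weighted cones for which every grading
admits derivations of negative degree. Theorem \ref{T:gr} concerns b) only, and
does not decide when a) holds. No proof below assumes the Zariski--Lipman
conjecture beyond the cases quoted above.

%------------------------------------------------------------------
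\section{Symbols and reduction modulo $p$}\label{S:modp}

\subsection{Notation}
In this section $S$ is a normal finitely generated domain over $\CC$ of
dimension $N$, and $U$ is the smooth locus of $Y=\Spec S$. Choose non-zero
elements $f_1,\dots,f_s\in S$ such that $U$ is the union of the open sets
$U_i=\{f_i\neq0\}$, and put $J=(f_1,\dots,f_s)$. By normality, vector fields
and differential operators on $U$ extend to $Y$. In particular
$\gr D(S)\subset\calO(T^*U)$.

Let $\calR(S)\subset\calO(T^*U)$ be the subalgebra generated by $S$ and
$\Der(S)$. It is finitely generated, because $\Der(S)$ is a finite $S$-module.

\begin{Def}
A finitely generated algebra $\calR$ with
$\calR(S)\subset\calR\subset\calO(T^*U)$ is called \emph{admissible}. For such
an algebra the preimage of $U$ in $Z=\Spec\calR$ is $T^*U$. The \emph{boundary}
is the closed subset $\partial Z=Z\setminus T^*U$, which is cut out by $J$. We
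call it \emph{small} if it has codimension at least two in $Z$ (or is empty).
\end{Def}

\begin{Thm}\label{T:small}
\begin{enumerate}
\item If $D(S)$ is finite over $\Delta(S)$, then $\calR(S)$ has small boundary.
\item If $\gr D(S)$ is finitely generated, then it has small boundary.
\end{enumerate}
\end{Thm}

The proof is completed in Section \ref{SS:proofsmall}. We begin with an
elementary criterion.

\begin{Lem}\label{L:koszul}
Let $M$ be a module over a commutative ring $Q$, let $g_1,\dots,g_s\in Q$, and
let $V\subset\Spec Q$ be the union of the sets $\{g_i\ne0\}$. The map
$M\to\Gamma(V,\widetilde M)$ is bijective if and only if the sequence
\begin{equation}\label{E:koszul}
0\to M\to M^{s}\to M^{\binom s2},\qquad
P\mapsto(g_iP),\quad (P_i)\mapsto(g_iP_j-g_jP_i),
\end{equation}
is exact.
\end{Lem}

\begin{proof}
Suppose that the map is bijective. An element killed by all $g_i$ vanishes on
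$V$, so it is zero. If $g_iP_j=g_jP_i$ for all $i,j$, then the fractions
$P_i/g_i$ glue to an element $P\in M$, and $g_iP=P_i$.

Conversely, suppose that \eqref{E:koszul} is exact. Each element of the kernel
or the cokernel of $M\to\Gamma(V,\widetilde M)$ is killed by a power of
$(g_1,\dots,g_s)$. A non-zero kernel would therefore contain a non-zero element
killed by all $g_i$, which is impossible. If the cokernel were non-zero, there
would be a section $P\notin M$ with $g_iP\in M$ for all $i$. By exactness
$g_iP=g_iP'$ for some $P'\in M$ and all $i$. Then $P=P'$ on $V$, a
contradiction.
\end{proof}

\subsection{Crystalline differential operators}\label{SS:cris}
For a smooth scheme $V$ over a ring $B$, let $\calD$ denote the enveloping
algebra of the tangent Lie algebroid of $V/B$. This sheaf is filtered by order,
has $\gr\calD=\Sym T_{V/B}$, and commutes with base change. Over $\CC$ it is
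the usual sheaf of differential operators.

Let $V$ be a smooth irreducible variety over a perfect field $k$ of
characteristic $p$. Then $\Gamma(V,\calD)$ has no zero divisors. By
\cite[\S1.3]{BMR} there is an injective ring homomorphism $\psi$ from
$\calO(T^*V)$ to the center of $\Gamma(V,\calD)$, compatible with restriction
to open subsets, such that
$$
\psi(f)=f^p,\qquad \psi(\delta)=\delta^p-\delta^{[p]}
$$
for a function $f$ and a vector field $\delta$. Here $\delta^{[p]}$ is the
vector field obtained by applying $\delta$ to functions $p$ times. If $\sigma$
is homogeneous of degree $d$ along the fibers, then $\psi(\sigma)$ has order
$pd$ and symbol $\sigma^p$.

\subsection{Integral models}\label{SS:models}
We treat the two parts of Theorem \ref{T:small} together. Put
$$
(A,\calR)=(\Delta(S),\calR(S))\ \text{ in case (1)},\qquad
(A,\calR)=(D(S),\gr D(S))\ \text{ in case (2)}.
$$
In both cases $D(S)$ is a finitely generated right $A$-module.

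Choose a finitely generated subring $B\subset\CC$ and a flat model $S_B$ of $S$
containing the $f_i$. We take them so that the corresponding open set
$U_B=\bigcup U_{i,B}$ is smooth over $B$, with geometrically integral fibers of
dimension $N$. Below we enlarge and localize $B$ finitely many times. The ring
$\Gamma(U_B,\calD)$ is a subring of $D(S)$, and it contains any given operator
once $B$ is large enough. A subscript $k$ denotes base change to a field $k$
over $B$.

The module $\Der_B(S_B)$ is the kernel of a Jacobian matrix. By generic
flatness we may therefore assume that it commutes with base change to any field.
Let $\delta_1,\dots,\delta_r$ be generators of this module. We now define a
model $A_B\subset\Gamma(U_B,\calD)$ of $A$ and a model
$\calR_B\subset\calO(T^*U_B)$ of $\calR$.

In case (1) both are generated by $S_B$ and the $\delta_j$. Filter $A_B$ by the
number of derivations in a product. Then $\gr A_B$ is a quotient of
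$\Sym_{S_B}\Der_B(S_B)$.

In case (2) choose operators $P_1,\dots,P_m$ whose symbols generate $\calR$,
including generators of $S_B$ and the $\delta_j$. Let $A_B$ be generated by the
$P_i$, and $\calR_B$ by their symbols. Give $P_i$ the degree equal to its
order. Take the commutators $[P_i,P_j]$, and the expressions obtained by
substituting the $P_i$ into a finite set of homogeneous defining relations of
$\calR$. Each of them is a linear combination of monomials in the $P_i$ of
smaller degree. We may assume that all coefficients involved lie in $B$ and, by
generic flatness, that the same relations define $\calR_B$. Then
$\gr A_B=\calR_B$ for the order filtration.

In both cases $\gr A_B$ is a commutative finitely generated $B$-algebra. So
$A_B$ is right noetherian. Moreover, any finitely generated right $A_B$-module
becomes flat over $B$ after inverting one non-zero element of $B$: apply generic
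flatness to the associated graded module of a good filtration.

Finally, choose a finite set of generators of the right $A$-module $D(S)$ which
contains $1$. Let $M_B\subset\Gamma(U_B,\calD)$ be the right $A_B$-module
generated by this set. In case (2) we take $M_B=A_B$. After enlarging $B$ we
have $S_BM_B\subset M_B$, since this is a finite number of conditions. Then
\begin{equation}\label{E:loc}
M_B\otimes_B\CC=D(S),\qquad
S_B[f_i^{-1}]\otimes_{S_B}M_B=\Gamma(U_{i,B},\calD).
\end{equation}
The second equality holds because $M_B$ contains all monomials in the
$\delta_j$, and the $\delta_j$ generate the tangent sheaf of $U_B$.

\begin{Lem}\label{L:basechange}
After localizing $B$, the following hold for the residue field $k$ of every
maximal ideal of $B$.
\begin{enumerate}
\item[(i)] The map $M_k\to\Gamma(U_k,\calD)$ is bijective.
\item[(ii)] The map $\calR_k\to\calO(T^*U_k)$ is injective, $\calR_k$ is a
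domain of dimension $2N$, and $\dim\calR_k/J\calR_k=\dim\calR/J\calR$.
\end{enumerate}
\end{Lem}

\begin{proof}
(i) Form the sequence \eqref{E:koszul} for the left $S_B$-module $M_B$ and the
elements $f_i$. Left multiplications commute with the right action of $A_B$, so
this is a complex of finitely generated right $A_B$-modules. It becomes exact
over $\CC$, by Lemma \ref{L:koszul} and the extension of operators from $U$ to
$Y$. Its cohomology at the terms $M_B$ and $M_B^s$ is finitely generated over
$A_B$, and hence is killed by a non-zero element of $B$. We invert this
element.

Localizing further, we make $M_B$ and the cokernel of the last map flat over
$B$. The sequence then stays exact after tensoring with $k$. By
\eqref{E:loc}, the sheaf on $U_k$ defined by $M_k$ is $\calD$. Now (i) follows
from Lemma \ref{L:koszul}.

(ii) Make $\calR_B$ and $\calR_B/f_1\calR_B$ flat over $B$. Then $f_1$ is not a
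zero divisor in $\calR_k$, and $\calR_k[f_1^{-1}]=\calO(T^*U_{1,k})$. This
gives the first two assertions. The last one is the generic constancy of the
dimension of fibers.
\end{proof}

Fix such a field $k$. It is finite, of some characteristic $p$. Put
$$
M=\Gamma(U_k,\calD),\qquad C=\psi(\calR_k).
$$
Thus $C$ is a central subring of $M$, isomorphic to $\calR_k$ as a ring.

\begin{Lem}\label{L:finite}
The $C$-module $M$ is finitely generated.
\end{Lem}

\begin{proof}
In case (1), let $\bar A\subset M$ be the subalgebra generated by $S_k$ and the
$\delta_j$. By Lemma \ref{L:basechange}(i), $M$ is a finitely generated right
$\bar A$-module. The $p$-th iterate of a derivation of $S_k$ is again a
derivation of $S_k$. Since derivations commute with our base change,
$\delta_j^{[p]}\in\sum_iS_k\delta_i$. Hence $C\subset\bar A$ and
$$
\delta_j^p\in C+\sum_iS_k\delta_i .
$$
Induction on the length of a product now shows that $\bar A$ is spanned over
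$C\cdot S_k$ by the monomials $\delta_1^{a_1}\cdots\delta_r^{a_r}$ with all
$a_j<p$. As $S_k$ is finite over $S_k^p\subset C$, the claim follows.

In case (2), flatness of $\gr A_B=\calR_B$ gives a filtration on $M=M_k$ with
associated graded ring $\calR_k$. By Lemma \ref{L:basechange}(ii) this is the
order filtration. The symbols of elements of $C$ include the $p$-th powers of
all homogeneous elements of $\calR_k$, and $\calR_k$ is finite over its subring
of $p$-th powers. So $M$ is finite over $C$.
\end{proof}

\subsection{Proof of Theorem \ref{T:small}}\label{SS:proofsmall}
Suppose that the boundary has a component of codimension one. By Lemma
\ref{L:basechange}(ii), there is then a prime $\grq\subset C$ of height one
containing $\psi(f_i)=f_i^p$ for all $i$.

The localization of $M$ at the central element $f_i^p$ is
$\Gamma(U_{i,k},\calD)$, and similarly for the products $f_i^pf_j^p$. So $M$
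equals its module of sections over the union of the sets $\{f_i^p\neq0\}$ in
$\Spec C$. By Lemma \ref{L:koszul}, the sequence \eqref{E:koszul} is exact for
$M$ and $g_i=f_i^p$. It remains exact after localization at $\grq$.

The ring $C_\grq$ is a local domain of dimension one, and the $f_i^p$ are
non-zero elements of its maximal ideal. So the union of the sets
$\{f_i^p\ne0\}$ in $\Spec C_\grq$ is the generic point. By Lemma
\ref{L:koszul} again, $M_\grq$ is a vector space over the fraction field of
$C$. But $M_\grq$ is non-zero, because $M$ has no zero divisors, and it is
finitely generated over $C_\grq$ by Lemma \ref{L:finite}. This contradicts
Nakayama's lemma. \qed

\subsection{Examples}

\subsubsection{}
Let $S=\CC[u,v]^{\pm1}$, so that $N=2$, and let $\xi,\eta$ be the symbols of
$\partial_u,\partial_v$. The algebra $\calR(S)$ is generated over $S$ by
$u\xi,u\eta,v\xi,v\eta$. Its boundary is the variety of $2\times2$ matrices of
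rank at most one, which is a divisor. On the other hand
$\gr D(S)=\CC[u,v,\xi,\eta]^{\pm1}$ has a boundary of dimension two. The
symbols of $\partial_u^2$, $\partial_u\partial_v$ and $\partial_v^2$ have poles
along the first boundary.

\subsubsection{}\label{SSS:free}
Suppose that $\Der(S)$ is a projective module. By normality,
$\calO(T^*U)=\Sym_S\Der(S)$. So every symbol is the symbol of an element of
$\Delta(S)$, and induction on the order gives $D(S)=\Delta(S)$. This is the
observation of \cite{Be,Re}. Here $Z$ is a vector bundle over $Y$, and the
boundary is the preimage of the singular locus.

%------------------------------------------------------------------
\section{Differential operators on cones and on surfaces}\label{S:cones}

\subsection{Passage to the normalization}\label{SS:norm}
Let $R$ be a reduced finitely generated algebra, let $\grp$ be a minimal prime
of $R$, and let $S$ be the normalization of $R/\grp$. The fraction field of $S$
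is $K=R_\grp$. Localization of operators gives a ring homomorphism
$D(R)\to D(K)$. We write $\Delta'$ for the image of $\Delta(R)$.

A derivation of $R$ induces a derivation of $K$ preserving $R/\grp$. By
Seidenberg's theorem \cite{Se}, it also preserves the normalization $S$. Thus
$\Delta'\subset\Delta(S)$. The ring $\Delta'$ is right noetherian, because
$\Delta(R)$ has a filtration whose associated graded ring is a quotient of
$\Sym_R\Der(R)$.

\begin{Lem}\label{L:norm}
Assume that $D(R)$ is finite over $\Delta(R)$.
\begin{enumerate}
\item $D(S)$ is a finitely generated right $\Delta'$-module. In particular it
is finite over $\Delta(S)$.
\item Smooth points of $\Spec S$ map to smooth points of $\Spec R$.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) Choose $c\in R\setminus\grp$ which lies in all other minimal primes and
satisfies $cS\subset R/\grp$. Then $c\grp=0$. For $P\in D(S)$ consider the
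composition
$$
R\longrightarrow S\overset{P}{\longrightarrow}S
\overset{c}{\longrightarrow}R/\grp\overset{c}{\longrightarrow}R .
$$
All arrows other than $P$ are $R$-linear, so this is an element of $D(R)$. Its
image in $D(K)$ is $c^2P$. Therefore $c^2D(S)$ is a right $\Delta'$-submodule
of the image of $D(R)$. That image is a noetherian $\Delta'$-module, and
$c^2D(S)\cong D(S)$.

(2) Let $N=\dim S$, and consider the Fitting ideal of $\Omega^1_R$ which cuts
out the points of embedding dimension greater than $N$. It is stable under any
derivation $\delta$, because it is preserved by the automorphism
$1+\varepsilon\delta$ of $R[\varepsilon]/(\varepsilon^2)$. Let $\grb$ be the
ideal that it generates in $S$. Then $\grb\neq0$, the zero set of $\grb$ is the
preimage of the singular locus of $\Spec R$, and all powers of $\grb$ are stable
under $\Delta'$.

Write $D(S)=\sum P_i\Delta'$, with finitely many $P_i$, of order at most $m$.
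Then
$$
D(S)(\grb^{m+1})\subset\sum P_i(\grb^{m+1})\subset\grb .
$$
Let $y$ be a smooth point of $\Spec S$ and let $0\neq g\in\grb^{m+1}$. Some
partial derivative of $g$ in local coordinates is non-zero at $y$. Clearing
denominators, we get $P\in D(S)$ with $(Pg)(y)\ne0$. So $\grb$ does not vanish
at $y$.
\end{proof}

\subsection{Symbols of negative weight}
Let $S=\bigoplus_{j\geq0}S_j$ be a normal finitely generated graded domain with
$S\neq S_0$. The grading defines an action of $\CC^*$ on $U$, and hence on
$T^*U$. We call the resulting grading of $\calO(T^*U)$ the \emph{weight}. The
symbol of an operator of degree $j$ has weight $j$. The geometric ingredient of
our theorems is the following statement, which is proved in Section
\ref{SS:proofneg}.

\begin{Prop}\label{P:neg}
A $\CC^*$-stable admissible algebra $\calR\subset\calO(T^*U)$ with small
boundary contains a non-zero element of negative weight.
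\end{Prop}

\subsection{Proofs of the results stated in the Introduction}
\

{\it Proof of Theorem \ref{T:graded}.}
Suppose that $D(R)$ is finite over $\Delta(R)$. Since $R$ is reduced and
$R\ne R_0$, some minimal prime $\grp$ does not contain $\bigoplus_{j>0}R_j$.
This prime is homogeneous. The normalization $S$ of $R/\grp$ is non-negatively
graded, and $S\neq S_0$.

By hypothesis $\Delta'$ lies in non-negative degrees. By Lemma
\ref{L:norm}(1), the degrees occurring in $D(S)$ are then bounded below. Since
$D(S)$ has no zero divisors, it has no non-zero element of negative degree. In
particular $\calR(S)$ has only non-negative weights. But $\calR(S)$ has small
boundary, by Lemma \ref{L:norm}(1) and Theorem \ref{T:small}(1). This
contradicts Proposition \ref{P:neg}. \qed

\medskip

{\it Proof of Theorem \ref{T:cone}.}
We use induction on $\dim R_1$. If $R_1=0$ there is nothing to prove.
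Otherwise Theorem \ref{T:graded} provides a non-zero homogeneous derivation
$\delta$ of negative degree. As $R$ is generated by $R_1$, its degree is $-1$,
and $\delta(x)=1$ for some $x\in R_1$. The derivation $\delta$ is locally
nilpotent, so $R=R'[x]$ with $R'=\ker\delta$. The algebra $R'\cong R/xR$ is
reduced and generated in degree one.

Let $W=\CC\langle x,\partial_x\rangle$. We have
$\Der(R)=\Der(R')[x]\oplus R\,\partial_x$, and
$$
D(R)=D(R')\otimes W,\qquad \Delta(R)=\Delta(R')\otimes W .
$$
A finite set of generators of $D(R)$ over $\Delta(R)$ lies in $M\otimes W$ for
some finitely generated right $\Delta(R')$-submodule $M\subset D(R')$. It
follows that $M=D(R')$. By induction $R'$ is a polynomial ring, and so is $R$.
\qed

\medskip

{\it Proof of Corollary \ref{C:hyp}.}
The ring $R$ is reduced, since $n\geq 2$ and the singularity is isolated. A
derivation of $R$ comes from a polynomial vector field $\delta$ with
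$\delta(f)=hf$. Subtracting $h/d$ times the Euler field, we may assume that
$\delta(f)=0$. The partial derivatives of $f$ form a regular sequence, so
$\delta$ is a combination of the fields
$(\partial_if)\partial_j-(\partial_jf)\partial_i$. These have degrees
$d-w_i-w_j\ge0$, and Theorem \ref{T:graded} applies. \qed

\medskip

{\it Proof of Theorem \ref{T:two}.}
The first assertion is Lemma \ref{L:norm}(2). Write $\widetilde Y=\Spec S$ and
$N=\dim S$. By Lemma \ref{L:norm}(1) and Theorem \ref{T:small}(1), the algebra
$\calR=\calR(S)$ has small boundary. We must show that $\Der(S)_\grq$ is free
for every prime $\grq$ of height at most two. This is clear if $S_\grq$ is
regular. So assume that $\grq$ has height two and lies in the singular locus.

The boundary has dimension at most $2N-2$, and $\dim S/\grq=N-2$. Hence the
fiber ring $\calR_\grq/\grq\calR_\grq$ has dimension at most $N$. It is a
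graded algebra over an infinite field, generated by the image of
$\Der(S)_\grq$. By Noether normalization and Nakayama's lemma, there are
$\delta_1,\dots,\delta_N\in\Der(S)_\grq$ such that $\calR_\grq$ is finite over
$\calR'=S_\grq[\delta_1,\dots,\delta_N]$.

The algebra $\calR\otimes_SK=\Sym_K\Der(K)$ has transcendence degree $N$ over
$K$, so the $\delta_i$ form a basis of $\Der(K)$. Thus $\calR'$ is a polynomial
ring over $S_\grq$. It is normal, and it has the same fraction field as
$\calR_\grq$. Therefore $\calR'=\calR_\grq$, and the $\delta_i$ form a basis of
$\Der(S)_\grq$.

For normal surfaces the converse is Example \ref{SSS:free}. \qed

\medskip

{\it Proof of Corollary \ref{C:lci}.}
By the first assertion of Theorem \ref{T:two}, $Y$ is smooth in codimension
one. If $Y$ is a local complete intersection, it is therefore normal by Serre's
criterion. In both cases the second assertion of Theorem \ref{T:two}, together
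with \cite{Ka} or \cite{Dr,GK}, shows that $\widetilde Y$ is smooth in
codimension two. By the first assertion, so is $Y$. \qed

\medskip

{\it Proof of Theorem \ref{T:gr}.}
The first claim follows from Theorem \ref{T:small}(2) and Proposition
\ref{P:neg}, applied to $\calR=\gr D(S)$.

For the second claim, the complement $V$ of the vertex in $\Spec S$ is a
principal $\CC^*$-bundle over $X$. Functions on $T^*V$ of degree $e$ along the
fibers and of weight $-j$ are sections of $\Sym^e\mathcal A\otimes L^{-j}$,
where $0\to\calO_X\to\mathcal A\to T_X\to0$ is the Atiyah sequence. This bundle
has a filtration with quotients $\Sym^dT_X\otimes L^{-j}$, $0\le d\le e$. By
the first claim one of these quotients has a non-zero section for some $e$ and
some $j>0$. Since $L$ is ample, $d>0$. \qed

\subsection{Proof of Proposition \ref{P:neg}}\label{SS:proofneg}
We need the following fact about two-dimensional cones.

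\begin{Lem}\label{L:residue}
Let $\Sigma$ be the spectrum of a normal two-dimensional finitely generated
non-negatively graded domain with degree zero part $\CC$. Let $o$ be its vertex
and $\xi$ its Euler vector field. There is no $\CC^*$-invariant regular
$1$-form $\alpha$ on $\Sigma\setminus\{o\}$ with $\alpha(\xi)=1$.
\end{Lem}

\begin{proof}
The singular points of $\Sigma$ are isolated, hence fixed by $\CC^*$. So
$\Sigma\setminus\{o\}$ is smooth. Its quotient by $\CC^*$ is a smooth
projective curve $E$. Choose a non-zero homogeneous function $f$ on $\Sigma$ of
degree $j>0$. The rational form
$$
\beta=\frac{df}{f}-j\alpha
$$
is invariant and satisfies $\beta(\xi)=0$. It is therefore the pull-back of a
rational $1$-form $\beta_0$ on $E$.

Let $e\in E$, let $F_e$ be the orbit lying over $e$, and let $m_e$ be the
multiplicity of the fiber. The form $\beta$ has at most a logarithmic pole along
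$F_e$, with residue $\operatorname{ord}_{F_e}f$. Hence $\beta_0$ has at most a
simple pole at $e$, with residue $\operatorname{ord}_{F_e}(f)/m_e\ge0$. As $f$
vanishes at $o$, it vanishes along a curve, so at least one residue is positive.
This contradicts the residue theorem.
\end{proof}

Now suppose that $\calR=\bigoplus_{j\ge0}\calR_j$ has only non-negative
weights. Put $Z=\Spec\calR$ and $Z^0=\Spec\calR_0$. The variety $Z^0$ is
irreducible. It is the fixed locus of $\CC^*$ in $Z$, and the inclusion
$\calR_0\subset\calR$ defines an invariant retraction $\pi:Z\to Z^0$.

Let $t\in\calR_0$ be the symbol of the Euler derivation of $S$. It is non-zero,
because $S\neq S_0$. Let $\xi$ be the vector field generating the action of
$\CC^*$ on $T^*U$, and let $\theta$ be the Liouville form. Then $\theta$ is
$\CC^*$-invariant, and
\begin{equation}\label{E:moment}
\theta(\xi)=t .
\end{equation}
In particular $t$ vanishes at every fixed point lying in $T^*U$. Since $t$ does
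not vanish identically on $Z^0$, we get $Z^0\subset\partial Z$. The boundary is
small, so
$$
r:=\dim Z-\dim Z^0\ \geq\ 2 .
$$

Choose a general point $b\in Z^0$. Then $t(b)\neq0$, the fiber
$Z_b=\pi^{-1}(b)$ has pure dimension $r$, and
$\dim(Z_b\cap\partial Z)\le r-2$. The fiber $Z_b$ is a cone with vertex $b$.
The projective scheme $\Proj\calO(Z_b)$ has dimension $r-1$, and the boundary
defines in it a closed subset of dimension at most $r-3$, empty if $r=2$. Cut it
by $r-2$ general very ample divisors and take an irreducible component of the
intersection. We obtain a complete curve disjoint from that subset.

The cone over this curve is an irreducible $\CC^*$-stable surface in $Z_b$. All
its points other than $b$ lie in $T^*U$. Let $\Sigma$ be its normalization.
Then $\Sigma$ is a cone as in Lemma \ref{L:residue}, and
$\Sigma\setminus\{o\}$ maps equivariantly to $T^*U$. The function $t$ is
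constant on $Z_b$, equal to $t(b)$. By \eqref{E:moment}, the pull-back $\alpha$
of $\theta/t(b)$ is an invariant regular $1$-form on $\Sigma\setminus\{o\}$
with $\alpha(\xi)=1$. This contradicts Lemma \ref{L:residue} and proves the
proposition. \qed

%------------------------------------------------------------------
\end{document}
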